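\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We construct a bounded strictly pseudoconvex domain in $\C^3$ with real analytic boundary, together with real analytic boundary data, for which the solution of the complex Homogeneous Monge-Amp\`ere equation is not $C^2$ on any open set. Thus the Bedford-Taylor solution, which is always $C^{1,1}$ for such data, need not have any partial regularity. The proof uses a Legendre transform to pass to a family of planar obstacle problems that are permuted by a subgroup of $\SL_2(\Z)$.
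\end{abstract}

\title[Nowhere $C^2$ Solutions of the HMAE]{A Nowhere $C^2$ Solution to the Complex Homogeneous Monge-Amp\`ere Equation with Real Analytic Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $\cD\subset\C^n$ be a smoothly bounded strictly pseudoconvex domain and $\phi$ a smooth function on $\partial\cD$. The Dirichlet problem for the complex Homogeneous Monge-Amp\`ere equation (HMAE) is to find a continuous function $u$ on $\overline\cD$ with
\begin{align*}
u&=\phi \text{ on }\partial\cD,\\
dd^cu&\ge0,\\
(dd^cu)^n&=0.
\end{align*}
Bedford-Taylor \cite{BT} proved that there is exactly one solution, namely the largest plurisubharmonic (psh) function with boundary values at most $\phi$. It is $C^{1,1}$ by a theorem of Krylov \cite{Krylov}, and it need not be $C^2$ \cite{BF,GS}.

In the standard example, due to Gamelin-Sibony, the solution is real analytic away from two real hypersurfaces. One may hope that something like this is always true, at least for real analytic data, so that $u$ is smooth on a large open set. There it could be studied through its Monge-Amp\`ere foliation \cite{BK}. Partial regularity of this kind was the aim of Chen-Tian \cite{ChenTian} for the HMAE on the product of a compact K\"ahler manifold with a disc. Ross-Witt Nystr\"om \cite{RWN} showed that the global harmonic discs predicted by that theory can be absent from an open set. Their argument does not prevent the solution from being smooth on a dense open set.

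\begin{definition*}
The \emph{singular set} of $u$ is the complement in $\cD$ of the largest open set on which $dd^cu$ has continuous coefficients.
\end{definition*}

We prove that for the classical Dirichlet problem there is no partial regularity at all.

\begin{maintheorem}\label{thm:main}
There are a bounded strictly pseudoconvex domain $\cD\subset\C^3$ with real analytic boundary, and a real analytic function $\phi$ on $\partial\cD$, such that the singular set of the solution to the HMAE is all of $\cD$. In particular the solution is not $C^2$ on any nonempty open set.
\end{maintheorem}

The domain fibres over a planar domain $Y$ with two holes, and its fibres are Reinhardt domains in $(\C^\times)^2$. Going around the holes changes the fibre coordinates by monomial maps, which generate a subgroup $\Gamma$ of finite index in $\SL_2(\Z)$. A Legendre transform along the fibres turns $u$ into a family of obstacle problems on the universal cover of $Y$, indexed by $p\in\R^2$. Their non-contact sets $\Omega_p$ play the role that the Hele-Shaw domains play in \cite{RWN}.

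For certain $p$ a component of the contact set has shrunk to a point. This produces a logarithmic singularity in the variable $p$, which is felt throughout the surrounding component of $\Omega_p$. One such $p$ of irrational slope gives a dense set of them, by the action of $\Gamma$. To conclude that every point is singular we need two more facts. The first is that all the sets $\Omega_p$ are connected, and we arrange this through a continuous version of the Euclidean algorithm. The second is that the Legendre transform does not collapse any open set, and this is where real analyticity is used.

\begin{remark*}
The domain $\cD$ is not simply connected, and the construction needs two fibre variables. We prove nothing about the ball, or about domains in $\C^2$.
\end{remark*}

\subsection*{Comparison with other works}

The idea of analysing the HMAE through a Legendre transform and the topology of a planar free boundary problem is taken from \cite{RWN}, and it rests on Kiselman's minimum principle \cite{Kiselman}. The survey \cite{RWNsurvey} describes the singularities that have been obtained in this way. For a single Hele-Shaw flow singular times are rare \cite{FRS}, and it is the monodromy that makes them dense here. The rate at which a hole closes in that flow has been much studied; see \cite{CKM} for recent results.

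For the Dirichlet problem in $\C^n$ we know of no earlier example with smooth data whose singular set has an interior point. A construction of Sibony gives smooth data for which no harmonic disc passes through a certain compact set, and Dujardin found $C^{1,\alpha}$ solutions whose current has no disc in its support; both are described in \cite{Dujardin}. In the K\"ahler setting, solutions that degenerate in the interior are constructed in \cite{RWNrank}, and by Xiao-Yao \cite{XY} and Guo-Sheng \cite{GuoSheng}. In those examples the solution is smooth near the degenerate points that are exhibited. Foliations for solutions that are assumed to be $C^3$ or $C^2$ are studied in \cite{BK,YY}, and Theorem \ref{thm:main} shows that these assumptions can fail on every open set.

Flat bundles with monodromy in $\SL_2(\Z)$ appear in the counterexample of Coeur\'e-Loeb \cite{CL} to the Serre problem, and Zaffran \cite{Zaffran} showed that over a thin annulus they are Stein. We apply Sakai's regularity theorem \cite{Sakai} to a real analytic obstacle in the same way as Hedenmalm-Shimorin \cite{HS}. The embedding into $\C^3$ uses Gromov's h-principle, in the spirit of Forstneri\v c's totally real embeddings of three-manifolds \cite{Forstneric}.

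\section{The Domain}\label{sec:domain}

\subsection{A Flat Bundle}

Let $\Gamma\subset\SL_2(\Z)$ be the free group generated by $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$, so that $\pm\Gamma$ is the principal congruence subgroup of level two. It acts freely on the upper half plane $\HH$, with quotient $\C\setminus\{0,1\}$. We write $\tilde A$ for the preimage in $\HH$ of a subset $A$ of the quotient. The operators $\nabla$ and $\Delta$ are always those of the Euclidean metric pulled back from $\C\setminus\{0,1\}$, and in local arguments we use the coordinate pulled back from there.

Let $\Gamma$ act on $p\in\R^2$ in the standard way, and on $w\in(\C/2\pi i\Z)^2$ by the inverse transpose. Put $x=\Re w$ and
$$M=\big(\HH\times(\C/2\pi i\Z)^2\big)/\Gamma .$$
This is a flat $(\C^\times)^2$-bundle over $\C\setminus\{0,1\}$. We denote by $T_A\subset M$ the bundle of tori $\{x=0\}$ over a set $A$. The pairing $\langle p,x\rangle$ is invariant, and so is the family of Euclidean norms
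$$\|p\|_z=\frac{|p_1-p_2z|}{\sqrt{\Im z}},\qquad z\in\HH .$$
The function $E(z)=\|(1,0)\|_z^2+\|(0,1)\|_z^2\ge2$ is proper on $\HH$, and
\begin{equation}\label{eq:E}
E^{-1/2}|p|\le\|p\|_z\le E^{1/2}|p|.
\end{equation}
Fix a figure eight $G$ onto which $\C\setminus\{0,1\}$ deformation retracts.

\begin{lemma}\label{lem:thin}
There are a neighbourhood $V$ of $G$ and a smooth $\chi\colon V\to[1/2,2]$ such that $\Delta(\chi F)\le-F$ on $\tilde V$, both for $F=E^{10}$ and for all the functions $F=\|p\|_z^2$.
\end{lemma}

\begin{proof}
By invariance, homogeneity and compactness, there is a $C\ge1$ such that all these functions satisfy $|\nabla F|+|\Delta F|\le CF$ over a fixed compact neighbourhood of $G$. Let $0\le\beta\le1$ be a cutoff function on $\C$ that equals $1$ near $G$, and put $\chi=1-(4C/\pi)\,\beta*\log|\cdot|$. If $\supp\beta$ has small enough area, then near $G$ we have $1/2\le\chi\le2$, $|\nabla\chi|\le1$ and $\Delta\chi=-8C$. Hence $\Delta(\chi F)\le-4CF$.
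\end{proof}

It follows that
\begin{equation}\label{eq:s}
s(z,x):=\max_p\big(\langle p,x\rangle-\chi(z)\|p\|_z^2\big)
\end{equation}
is a smooth psh function on the part of $M$ over $V$. It is a positive definite quadratic form in $x$. We also get a maximum principle.

\begin{lemma}\label{lem:max}
Let $g$ be subharmonic on an open set $\Omega\subset\tilde V$, with $g\le CE$ for some $C$. If $\limsup g\le0$ at every boundary point of $\Omega$ in $\HH$, then $g\le0$.
\end{lemma}

\begin{proof}
For $\delta>0$ the function $g-\delta\chi E^{10}$ is subharmonic, and it is negative outside a compact subset of $\HH$. So it is nonpositive. Now let $\delta\to0$.
\end{proof}

The next statement is proved in Section \ref{sec:embed}, using only what has been said so far.

\begin{proposition}\label{prop:embed}
Some neighbourhood of $T_G$ in $M$ is biholomorphic to a domain in $\C^3$.
\end{proposition}

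We shrink $V$ so that this neighbourhood contains $T_V$.

\subsection{The Modular Coordinate}

For $\zeta\in\HH$ let $\eta(\zeta)=\max\{\Im\gamma\zeta:\gamma\in\SL_2(\Z)\}$. The set $\{\eta>1\}$ is a disjoint union of horodiscs, one for each line of rational slope in $\R^2$ (the vertical line included). The \emph{standard horodisc} $\{\Im\zeta>1\}$ belongs to the line $p_2=0$, and in it we write $\zeta=\xi+i\eta$. Any other horodisc becomes the standard one when a suitable element of $\SL_2(\Z)$ is applied to both $\zeta$ and $p$.

The surface $\{\eta\le7\}/\Gamma$ is a compact pair of pants. We move it into $V$ by an isotopy whose final map is real analytic. Lifting the inverse of this map gives an equivariant real analytic diffeomorphism $z\mapsto\zeta(z)$ from a subset of $\tilde V$ onto $\{\eta\le7\}$. It is not holomorphic, and it will only be used to write down functions. From now on $\eta$ means $\eta(\zeta(z))$, and we set
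$$\Sigma_c=\{\eta<c\}\subset V,\qquad N(z,p)=\|p\|_{\zeta(z)}.$$
By compactness, $N(z,p)$ is uniformly comparable to $\|p\|_z$. The $C^3$ distance between two invariant functions of $(z,p)$ that are homogeneous of degree one in $p$ is measured on $\{1/2\le N\le2\}/\Gamma$.

\subsection{Construction of the Domain}

Consider an open subset of $M$ of the form $\{x\in B_z\}$, where each $B_z\subset\R^2$ is bounded, symmetric about $0$ and strongly convex. Write
$$h(z,p)=\sup_{x\in B_z}\langle p,x\rangle,\qquad k=-\Delta h .$$
If $h$ is $C^3$ for $p\ne0$, then \emph{the boundary is strictly pseudoconvex at the point of $\partial B_z$ with normal $p$ if and only if $k(z,p)>0$}. Indeed, let $p(\theta)=(\cos\theta,\sin\theta)$ and $\ell=\langle p(\theta),x\rangle-h(z,p(\theta))$. Then $\max_\theta\ell$ is a local defining function. Its complex Hessian at a boundary point is $\frac14k|dz|^2+|\partial\ell_\theta|^2/|\ell_{\theta\theta}|$, and the forms $dz$, $\partial\ell$, $\partial\ell_\theta$ are linearly independent.

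\begin{proposition}\label{prop:domain}
For every $\epsilon>0$ there is a strictly pseudoconvex domain $\cD=\{z\in Y,\ x\in B_z\}\Subset M$ with real analytic boundary such that the following hold.
\begin{enumerate}
\item $Y$ is a pair of pants with real analytic boundary, $\overline\Sigma_5\subset Y\Subset\Sigma_7$, and $\tilde Y$ is connected and simply connected.
\item The sets $B_z$ are symmetric and strongly convex, and they shrink to $\{0\}$ as $z\to\partial Y$. For $p\ne0$ the function $h$ is real analytic and $k>0$.
\item Over $\overline\Sigma_5$ the function $k$ is $\epsilon$-close to $N$ in $C^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h^0(\cdot,p)$ be the Green potential of $N(\cdot,p)$ on $\tilde\Sigma_7$. By \eqref{eq:E}, on $|p|=1$ the $p$-derivatives of $N$ of order at most ten are $O(E^{10})$. By Lemma \ref{lem:thin}, the Green potential of $E^{10}$ is at most $\chi E^{10}$. Dominated convergence and interior elliptic estimates therefore show that $h^0$ is $C^{10}$ for $p\ne0$, with $-\Delta h^0=N$. The function $h^0$ is invariant, and for fixed $z$ it is a positive superposition of Euclidean norms. So it is the support function of a symmetric strongly convex set $\{x:\nu(z,x)<1\}$, where $\nu(z,\cdot)$ is a norm and $\nu$ is $C^9$ for $x\ne0$. By the criterion above, $r_1=e^{\Lambda(\nu-1)}-1$ is strictly psh near $\{\nu=1\}$ over $\overline\Sigma_6$ when $\Lambda$ is large.

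It remains to close up the domain. Let $\rho$ be a smooth strictly subharmonic defining function for $\Sigma_6$ and put $r_2=\rho+\delta s$, which is strictly psh. Take $\delta>0$ so small that $r_2<0$ on $\{\nu\le1\}$ over $\overline\Sigma_5$. Let $r$ be a regularized maximum of $r_1$ and $r_2$, with a small regularization parameter. Near its zero set, $r$ is $C^9$ and strictly psh, and it is even and strongly convex in $x$. Its differential does not vanish there: for $x\ne0$ this follows from convexity and evenness, and for $x=0$ it holds because $dr=d\rho$. Over $\overline\Sigma_5$ we have $\{r<0\}=\{\nu<1\}$.

Now approximate $r$ in $C^9$, near its zero set, by a real analytic function on $(\HH\times\R^2)/\Gamma$ that is even in $x$. The zero set of this function bounds the required domain. The set $Y$ is a small perturbation of $\Sigma_6$, and by the implicit function theorem $h$ is $C^8$-close to $h^0$ over $\overline\Sigma_5$.
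\end{proof}

If all the $B_z$ are multiplied by a small constant $c$, then by Proposition \ref{prop:embed} we may regard $\cD$ as a bounded strictly pseudoconvex domain in $\C^3$ with real analytic boundary. For functions of $(z,x)$, this rescaling is induced by the local biholomorphism $w\mapsto cw$. It therefore preserves plurisubharmonicity, the HMAE and the singular set. All our functions will depend only on $(z,x)$, so we omit $c$ from the notation.

\section{The Legendre Transform}

Let $\phi\ge0$ be a continuous function on $\overline Y$ that vanishes on $\partial Y$, and let $u$ be the solution to the HMAE on $\cD$ with boundary data $\phi(z)$. The maximum of $u$ over $\Im w$ is a well defined continuous psh function with the same boundary values, so it equals $u$. Thus $u=u(z,x)$, and $u$ is convex in $x$. It is also nonnegative, and by uniqueness it is even in $x$.

For $(z,p)\in\tilde Y\times\R^2$ define
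$$\psi(z,p)=\min_{x\in\overline B_z}\big(u(z,x)-\langle p,x\rangle\big),\qquad f(z,p)=\phi(z)-h(z,p),\qquad v=f-\psi .$$
Note that $f$ is the minimum of the same expression over $\partial B_z$. The \emph{non-contact set} and the \emph{contact set} are
$$\Omega_p=\{z\in\tilde Y:v(z,p)>0\},\qquad C_p=\tilde Y\setminus\Omega_p .$$
So $z\in\Omega_p$ exactly when no minimizer lies on $\partial B_z$. If $x$ is a minimizer, then $-x$ is a supergradient of $\psi(z,\cdot)$ at $p$. Hence the minimizer is unique whenever $\psi(z,\cdot)$ is differentiable at $p$.

\begin{proposition}[Basic properties]\label{prop:legendre}\
\begin{enumerate}
\item $\psi$ is continuous and $\Gamma$-invariant. It is even and concave in $p$, and $|\psi(z,p+e)-\psi(z,p)|\le h(z,e)$.
\item $\psi(\cdot,p)$ is subharmonic on $\tilde Y$ and harmonic on $\Omega_p$.
\item $0\le v\le\phi$, and $v(\cdot,0)=\phi$.
\end{enumerate}
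\end{proposition}

\begin{proof}
Part (1) is immediate from the definition, and subharmonicity is Kiselman's minimum principle \cite{Kiselman}.

Let $z_0\in\Omega_p$. Choose a compact convex $B\subset B_{z_0}$ containing all the minimizers in its interior. If $D$ is a small enough disc around $z_0$, then $B$ has the same property for all $z\in\overline D$, and $u-\langle p,x\rangle>\max_{\overline D}\psi$ on $\overline D\times\partial B$. Let $H$ be the harmonic function on $D$ with boundary values $\psi(\cdot,p)$. The pluriharmonic function $H+\langle p,x\rangle$ is at most $u$ on the boundary of $\{z\in D,\ x\in B\}$. By the comparison principle this also holds inside. So $H\le\psi$, which proves (2).

The function $\psi(\cdot,0)$ descends to a subharmonic function on $Y$ that lies between $0$ and $\phi$, so it vanishes. Finally, $u\ge0$ gives $\psi\ge-h$. These two facts prove (3).
\end{proof}

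\section{The Boundary Data}

We shall prescribe $\mu=-\Delta\phi$. The Laplacian of the obstacle $f$ is then
$$\kappa=k-\mu .$$
For $p\neq0$ it is positive wherever $\mu\le0$. On $\{\mu>0\}$ we put
$$K(z,p)=k(z,p)/\mu(z),$$
so that $\{\kappa<0\}=\{K<1\}$. We want this set to be connected for every $p$.

\subsection{Connected Sublevel Sets}

Fix a smooth nonincreasing function $\mu^0(\eta)$ with the following properties. It equals $1$ for $\eta\le2$, it has a simple zero at $\eta=4$, and the only critical point of $\sqrt\eta\,\mu^0(\eta)$ in $(0,4]$ is a nondegenerate maximum at $\eta=3$. For $p\ne0$ of rational slope, let $L_p$ be the horocycle $\{\eta=3\}$ in the horodisc belonging to $p$.

Our model for $K$ is $K^0=N/\mu^0$. Where $\eta<2$ it equals $N$, which has no critical points in $z$ because $\log N^2$ is a Busemann function of $\zeta$. In the standard horodisc, with $P=p_1-p_2\xi$, we have
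\begin{equation}\label{eq:model}
(K^0)^2=\frac{P^2}{\eta\,\mu^0(\eta)^2}+\frac{p_2^2\,\eta}{\mu^0(\eta)^2}.
\end{equation}
At a critical point, the $\xi$-derivative gives $p_2P=0$. If $P=0$ the $\eta$-derivative is positive, and if $p_2=0$ it vanishes only at $\eta=3$. So $K^0(\cdot,p)$ has no critical points when $p$ has irrational slope, and otherwise its critical set is $L_p$.

A general perturbation would break $L_p$ into isolated local minima. Condition (b) below prevents this.

\begin{definition}
A smooth function $\mu$ on $\overline Y$ is \emph{$\epsilon$-admissible} if
\begin{enumerate}
\item[(a)] for some $c\in(4,5)$, it is $\epsilon$-close to $\mu^0$ in $C^3(\overline\Sigma_c)$ and negative on $\overline Y\setminus\Sigma_c$, and
\item[(b)] $d_zK(\cdot,p)=0$ along $L_p$ for every $p\ne0$ of rational slope.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:connected}
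There is an $\epsilon_0>0$ with the following property. Suppose $\cD$ satisfies Proposition \ref{prop:domain} with $\epsilon\le\epsilon_0$, and $\mu$ is $\epsilon_0$-admissible. Then for all $p\ne0$ the set $\{K(\cdot,p)<1\}$ is connected or empty. Moreover $K(\cdot,p)$ has critical points only if $p$ has rational slope, in which case they lie on $L_p$ and are global minima.
\end{proposition}

\begin{proof}
We first show that there is a $\theta<1$ such that the following holds.
\begin{itemize}
\item[$(*)$] Any $z$ with $\mu(z)>0$ can be joined, by a path along which $K(\cdot,p)$ does not increase, either to $L_p$ or to a point where $K\le\theta K(z,p)$.
\end{itemize}

In the standard horodisc, where $P\ne0$, put $\sigma=p_2/P$. By homogeneity and invariance, $K=|P|\,F(\xi,\eta,\sigma)$ with $F$ periodic in $\xi$. The corresponding function $F^0$ for the model does not depend on $\xi$. Using \eqref{eq:model}, fix small $\delta,\delta'>0$ such that for $|\sigma|\le2\delta'$ the function $F^0$ is strongly convex in $\eta\in[3-\delta,3+\delta]$, with an interior minimum. We call $\{|\eta-3|\le\delta,\ |\sigma|\le\delta'\}$ a \emph{box}; there is one for each horodisc.

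For small $\epsilon_0$ the function $F$ is also strongly convex in $\eta$ there. Let $F^*(\xi,\sigma)$ be its minimum, attained at $\eta^*(\xi,\sigma)$. By (b), $\eta^*(\xi,0)=3$ and $F^*(\xi,0)$ is constant. Also $F^*$ is $C^2$-close to a function of $\sigma$ alone. So if $\delta'$ and then $\epsilon_0$ are small enough,
$$|\partial_\xi\log F^*|\le|\sigma|/4,\qquad|\sigma\,\partial_\sigma\log F^*|\le1/4\qquad\text{for }|\sigma|\le2\delta'.$$
For fixed $p$ we have $d\log|P|/d\xi=-\sigma$ and $d\sigma/d\xi=\sigma^2$. Hence along the curve $\eta=\eta^*$, when $0<|\sigma|\le2\delta'$,
\begin{equation}\label{eq:slide}
\frac{d\log K}{d\log|P|}\ge\frac12 .
\end{equation}
Starting in a box, first move vertically to $\eta=\eta^*$. If $\sigma=0$ we have reached $L_p$. If not, follow the curve $\eta=\eta^*$ until $|P|$ is halved. This doubles $\sigma$, and by \eqref{eq:slide} it divides $K$ by at least $\sqrt2$. We also see that the only critical points in a box are those on $L_p$.

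Outside the interiors of the boxes, $\mu^0\nabla N-N\nabla\mu^0$ has no zero on $\{\mu^0\ge0,\ N=1\}$, and this set is compact modulo $\Gamma$. So for small $\epsilon_0$ we have $|\nabla\log K|\ge c>0$ on $\{\mu>0\}$ outside the boxes. Follow the downward gradient line of $K$ at unit speed. It stays in $\{\mu>0\}$, since $K$ blows up at the boundary of this set. Within unit time it either enters a box or reduces $K$ by the factor $e^{-c}$. This proves $(*)$ and locates all the critical points.

Suppose $p$ has rational slope. Since $\eta$ is bounded on $\tilde Y$, the function $N(\cdot,p)$ has a positive lower bound, and hence so does $K(\cdot,p)$. Iterating $(*)$ therefore joins every point to $L_p$ without increasing $K$. As $K$ is constant on $L_p$, the proposition holds for this $p$.

Suppose $p$ has irrational slope. By $(*)$, each component of $\{K<1\}$ contains points where $K$ is arbitrarily small. If such a point has $\eta>2$, move it vertically down to $\eta=2$. On the way $N$ changes by a bounded factor. Also $\mu$ drops by at most a bounded factor, because it is decreasing in $\eta$ near $\eta=4$ and bounded below elsewhere on the path. So each component contains points of $\{\eta\le2\}$ where $N$ is arbitrarily small.

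Join two such points by a hyperbolic geodesic in the variable $\zeta$, and replace each piece lying in $\{\eta>2\}$ by an arc of the horocycle $\{\eta=2\}$. The function $N^2$ is convex along geodesics, and by \eqref{eq:model} it is convex along these horocycles. So on the whole path $N$ is at most its maximum at the two ends. Since $K\le2N$ on $\{\eta\le2\}$, the path lies in $\{K<1\}$.
\end{proof}

\subsection{Creating an Island}

We now fix the domain. Condition (b) concerns the three closed curves $\{\eta=3\}\subset Y$. In the standard horodisc, both $k(z,(1,0))$ and $N(z,(1,0))=\eta^{-1/2}$ descend to a neighbourhood of the corresponding curve, and $\mu^0=a\eta^{-1/2}+O((\eta-3)^2)$ for a constant $a>0$. Near each of the three curves, add to $\mu^0$ the function $a(k-N)(z,(1,0))$ multiplied by a fixed cutoff. The result $\mu_1$ satisfies (b). We fix $\cD$ with $\epsilon\le\epsilon_0$ so small that $\mu_1$ is $(\epsilon_0/2)$-admissible.

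Where $\eta>4$, admissibility requires little more than that $\mu$ be negative. We use this freedom next.

\begin{proposition}\label{prop:data}
There is a function $\phi$, real analytic near $\overline Y$, positive on $Y$ and zero on $\partial Y$, such that $\mu=-\Delta\phi$ is $\epsilon_0$-admissible and the following holds. There are a disc $D\Subset\tilde Y$ on which $\mu<0$, and a vector $p^0$ of irrational slope, with
$$\partial D\subset\Omega_{\lambda p^0}\ \text{ for }0\le\lambda\le1,\qquad C_{p^0}\cap D\ne\emptyset .$$
\end{proposition}

\begin{proof}
Take a disc $D\Subset\{4<\eta<5\}$ in $Y$, and identify it with one of its lifts. Let $\beta\ge0$ be a smooth function whose support is a smaller closed disc in $D$. With $\mathcal G$ the Green operator of $Y$, put
$$\phi_t=\mathcal G\big(\max(\mu_1,0)-t\beta\big).$$
Let $t_0>0$ be the first $t$ for which $\phi_t$ has a zero in $\supp\beta$. The function $\phi_{t_0}$ is superharmonic on $Y\setminus\supp\beta$, so it is positive there. In particular $\phi_{t_0}\ge0$.

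Apply Proposition \ref{prop:legendre} with data $\phi_{t_0}$. Since $v(\cdot,0)>0$ on $\partial D$, there is a small $p^0$ of irrational slope such that
\begin{equation}\label{eq:open1}
v(\cdot,\lambda p^0)>0\text{ on }\partial D\quad\text{for }0\le\lambda\le1 .
\end{equation}
The function $(\psi+h)(\cdot,p^0)$ lies between $0$ and $\phi_{t_0}$, so it has a minimum in $D$. As $h(\cdot,p^0)$ is strictly superharmonic, it follows that
\begin{equation}\label{eq:open2}
\psi(\cdot,p^0)\text{ is not harmonic on }D.
\end{equation}
A uniformly small change in the data causes a uniformly small change in $u$ and $\psi$. So \eqref{eq:open1} and \eqref{eq:open2} hold for all data uniformly close to $\phi_{t_0}$.

Fix $t<t_0$ close to $t_0$. By the Hopf lemma, $\phi_t\ge(t_0-t)\mathcal G\beta\ge c\dist(\cdot,\partial Y)$ for some $c>0$. Choose a smooth $\mu_2$ that equals $\mu_1$ near $\overline\Sigma_4$, is negative where $\eta>4$, and is uniformly close to $\max(\mu_1,0)-t\beta$.

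Next, approximate $\mu_2$ in $C^3(\overline Y)$ by a real analytic $\mu$ with the same $1$-jet along the real analytic curves $\{\eta=3\}$. To do this, use Cartan's Theorem B to find a real analytic $\mu_*$ on the plane with this jet, and a real analytic defining function $g$ for the union of the curves. Then approximate the smooth function $(\mu_2-\mu_*)/g^2$ by polynomials.

For a close enough approximation, $\mu$ is $\epsilon_0$-admissible and negative on $\overline D$. The function $\phi=\mathcal G\mu$ is real analytic across $\partial Y$, since $\mu$ and $\partial Y$ are real analytic. Finally, $|\phi-\phi_t|$ is at most a small multiple of $\dist(\cdot,\partial Y)$. So $\phi$ is positive on $Y$ and satisfies \eqref{eq:open1} and \eqref{eq:open2}. By Proposition \ref{prop:legendre}(2), the second of these forces $C_{p^0}$ to meet $D$.
\end{proof}

From now on $\phi$ is this function.

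\section{The Contact Sets}

By Proposition \ref{prop:legendre}, for $p\ne0$ we have $v\ge0$ and $\Delta v\le\kappa$, with equality on $\Omega_p$. Where $\kappa>0$ this is the classical obstacle problem, and we use two standard facts about it (see \cite{Caffarelli}). First, $v$ is $C^{1,1}$ in $z$ there, and $\Delta v=\kappa\mathbf 1_{\Omega_p}$. Second, if $\kappa\ge c>0$ on a closed disc of radius $r$ centred at a point of $\Omega_p$, then $v\ge cr^2/4$ somewhere in that disc. Since $v$ is continuous in $(z,p)$, the second fact gives
\begin{equation}\label{eq:persist}
z\in\operatorname{int}C_p\text{ and }\kappa(z,p)>0\quad\Longrightarrow\quad z\in C_{p'}\text{ for all $p'$ near }p.
\end{equation}

\begin{lemma}\label{lem:omega}
Let $p\ne0$. Then $\Omega_p$ is connected or empty. If $z\in C_p$, then $\kappa(z,p)>0$, unless $z\in L_p$ and $\Omega_p=\emptyset$.
\end{lemma}

\begin{proof}
On $\{\kappa<0\}$ the function $v$ is nonnegative and strictly superharmonic, so this set lies in $\Omega_p$. It also meets every component of $\Omega_p$. Otherwise $v$ would be subharmonic on that component, and since $0\le v\le\phi$, Lemma \ref{lem:max} would give $v=0$ there. So the first statement follows from Proposition \ref{prop:connected}.

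Suppose $z\in C_p$ and $\kappa(z,p)=0$, so that $K(z,p)=1$. Assume first that $d_zK\ne0$. Then $\{\kappa<0\}$ contains a disc with $z$ on its boundary. By the Hopf lemma, the mean of $v$ over the disc of radius $r$ around $z$ is at least $cr$. But $v(z)=0$ and $\Delta v\le C$, so this mean is $O(r^2)$, a contradiction. Hence $z$ is a critical point of $K$. By Proposition \ref{prop:connected}, $z\in L_p$ and $\{\kappa<0\}$ is empty, and therefore so is $\Omega_p$.
\end{proof}

We need the following description of the free boundary.

\begin{theorem}[Sakai {\cite[Thm.\ 5.2]{Sakai}}]
Let $\Omega\subset\C$ be open and let $z_0$ be a non-isolated point of $\partial\Omega$. Suppose that near $z_0$ there is a function $S$, holomorphic on $\Omega$ and continuous on $\overline\Omega$, with $S(z)=\bar z$ on $\partial\Omega$. Then near $z_0$ one of the following holds.
\begin{enumerate}
\item[(i)] $\Omega$ is one side of a regular real analytic arc.
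\item[(ii)] $\Omega$ has two components, bounded by distinct regular real analytic arcs that are tangent at $z_0$.
\item[(iii)] $\Omega$ is one side of a simple arc that is regular and real analytic except for a cusp at $z_0$.
\item[(iv)] $\partial\Omega$ is contained in a regular real analytic arc, and $\Omega$ is the complement of $\partial\Omega$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:noslit}
Let $p\ne0$, and let $z_0\in\tilde Y\cap\partial\Omega_p$ be a non-isolated point of $C_p$. Then $z_0$ lies in the closure of a connected component of $\operatorname{int}C_p$.
\end{lemma}

\begin{proof}
The point $z_0$ is not isolated in $\partial\Omega_p$, and $\kappa(z_0,p)>0$ by Lemma \ref{lem:omega}. Write $\partial_zf=Q(z,\bar z)$ with $Q$ holomorphic. The derivative of $Q$ in its second variable is $\kappa/4\ne0$. So we can solve $Q(z,S(z))=\partial_z\psi(z,p)$ near $z_0$, with $S(z_0)=\bar z_0$. The function $S$ is continuous, holomorphic on $\Omega_p$, and equal to $\bar z$ on $C_p$, where $\nabla v=0$. Thus Sakai's theorem applies. In cases (i)--(iii) the conclusion holds, both at $z_0$ and at all nearby boundary points.

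In case (iv) the set $C_p$ has measure zero near $z_0$, so $\Delta v=\kappa$ there and $v$ is real analytic. Its zeros accumulate along the arc, so near $z_0$ the set $C_p$ is the whole arc. The points of type (iv) therefore form a one-dimensional submanifold of $\tilde Y$. It is closed, since by the previous paragraph it cannot accumulate at a point of type (i)--(iii). As $\tilde Y$ is simply connected, the component of this submanifold through $z_0$ separates $\tilde Y$. There are points of $\Omega_p$ on both sides, which contradicts Lemma \ref{lem:omega}.
\end{proof}

\begin{proposition}\label{prop:diff}
Let $p\in\R^2$. The function $\psi(z,\cdot)$ is differentiable at $p$ for every $z\in\Omega_p$, and $\nabla_p\psi(\cdot,p)$ is harmonic on $\Omega_p$. It is also differentiable at $p$ if $z$ is a non-isolated point of $C_p$ with $\eta\ne3$.
\end{proposition}

\begin{proof}
For $e\in\R^2$ let $\psi'_e(z)$ be the one-sided derivative of $\psi(z,\cdot)$ at $p$ in the direction $e$. On compact subsets of $\Omega_p$ it is a monotone limit of harmonic functions, and $|\psi'_e|\le h(\cdot,e)$. So it is harmonic on $\Omega_p$.

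Let $z_0$ be a non-isolated point of $C_p$ with $\kappa(z_0,p)>0$. Here $p\ne0$, because $C_0=\emptyset$. We claim that
\begin{equation}\label{eq:bdry}
\psi'_e-\partial_ef\ \text{ vanishes at $z_0$ and is continuous there.}
\end{equation}
If $z_0\in\operatorname{int}C_p$ this follows from \eqref{eq:persist}. Otherwise, work in a small disc around $z_0$ on which $\kappa>0$. For small $\delta>0$ put
$$d_\delta=|v(\cdot,p+\delta e)-v(\cdot,p)|/\delta .$$
These functions are uniformly bounded. Where $d_\delta>0$, the larger of the two terms is positive, so its Laplacian equals the corresponding $\kappa$. The Laplacian of the smaller term is at most its own $\kappa$. Hence $\Delta d_\delta\ge-C$ on $\{d_\delta>0\}$, and so on the whole disc, with $C$ independent of $\delta$.

The pointwise limit of $d_\delta$ is $d=|\psi'_e-\partial_ef|$. If $d^*$ is its upper semicontinuous regularization, then $d^*+C|z|^2$ is subharmonic. By \eqref{eq:persist}, $d^*=0$ on $\operatorname{int}C_p$. A connected planar set with more than one point is non-thin at every point of its closure \cite[Thm.\ 3.8.3]{Ransford}. So Lemma \ref{lem:noslit} gives $d^*(z_0)=0$, which proves \eqref{eq:bdry}. Together with Lemma \ref{lem:omega}, this proves the last sentence of the proposition.

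Now suppose $\Omega_p\ne\emptyset$ and consider $J=-(\psi'_e+\psi'_{-e})$ on $\Omega_p$. It is harmonic and satisfies $0\le J\le2h(\cdot,e)\le CE$. So it extends harmonically across the isolated points of $C_p$. It tends to zero at the other boundary points in $\tilde Y$ by \eqref{eq:bdry}, and at points of $\partial\tilde Y$ because $h$ does. By Lemma \ref{lem:max}, $J=0$. A concave function with two-sided derivatives in all directions is differentiable.
\end{proof}

\section{Vanishing Islands and Proof of Theorem \ref{thm:main}}

We call $p$ \emph{singular} if $C_p$ has an isolated point.

\begin{proposition}\label{prop:dense}
The singular $p$ are dense in $\R^2$.
\end{proposition}

\begin{proof}
Take $D$ and $p^0$ from Proposition \ref{prop:data}. Let $\lambda$ be the least number in $[0,1]$ for which $C_{\lambda p^0}$ meets $\overline D$, and put $p^*=\lambda p^0$. Then $\lambda>0$, and $C_{p^*}\cap\overline D\subset D$. By \eqref{eq:persist} and the minimality of $\lambda$, this set has no interior. By Lemma \ref{lem:noslit} its points are isolated, so $p^*$ is singular.

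The set of singular $p$ is invariant under $\pm\Gamma$. It is classical (see \cite{Hedlund}) that the orbit of a vector of irrational slope is dense, and we recall why. By the Euclidean algorithm, the $\SL_2(\Z)$-orbit of $p^*$ contains arbitrarily short vectors. The same is then true for the finite index subgroup $\pm\Gamma$. Along with a short vector $(a,b)$, where $b\ne0$, the orbit contains $(a+2jb,b)$ for all $j\in\Z$. So its closure contains the line $p_2=0$, and the images of this line under $\pm\Gamma$ are dense.
\end{proof}

\begin{proposition}\label{prop:log}
If $p$ is singular and $z_0\in\Omega_p$, then $\psi(z_0,\cdot)$ is not $C^2$ in any neighbourhood of $p$.
\end{proposition}

\begin{proof}
On $\Omega_p$ put $g=\langle p,\nabla_p\psi(\cdot,p)\rangle$ and
$$R_\delta=\psi(\cdot,p)+\delta g-\psi(\cdot,(1+\delta)p).$$
By concavity $R_\delta\ge0$. We will show that for small $\delta>0$,
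\begin{equation}\label{eq:log}
R_\delta(z_0)\ge\frac{c\,\delta}{\log(1/\delta)}
\end{equation}
with $c>0$. This suffices, since $C^2$ regularity would give $R_\delta(z_0)=O(\delta^2)$.

Let $z^*$ be an isolated point of $C_p$. Take a closed disc of radius $r_0$ around $z^*$ that contains no other point of $C_p$ and on which $\kappa>0$. Both $\psi(\cdot,p)$ and $g$ extend harmonically across $z^*$. The function $g+h(\cdot,p)$ is nonnegative and strictly superharmonic, so its value $a$ at $z^*$ is positive. Since $\psi\le f$, with equality at $(z^*,p)$, we get
$$R_\delta(z^*)\ge a\delta .$$

On the disc we have $-C\le\Delta R_\delta\le0$, uniformly for small $\delta$. Let $m(r)$ be the mean of $R_\delta$ over the circle of radius $r$ around $z^*$. The lower bound on the Laplacian gives $m(r)\ge a\delta-Cr^2$. So $m(r_\delta)\ge a\delta/2$, where $r_\delta=\sqrt{a\delta/(2C)}$. The upper bound says that $m$ is concave in $\log r$. As $m(r_0)\ge0$, it follows that
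$$m(r_0/2)\ge\frac{a\delta}{2}\cdot\frac{\log2}{\log(r_0/r_\delta)}.$$

Because $\Omega_p$ is connected, there is a domain $U\Subset\Omega_p$ containing both $z_0$ and the circle of radius $r_0/2$. For small $\delta$ the function $R_\delta$ is harmonic and nonnegative on $U$. Harnack's inequality now gives \eqref{eq:log}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
As explained at the end of Section \ref{sec:domain}, we may regard $\cD$ as a domain in $\C^3$, and $\phi$ is real analytic on its boundary. Suppose that $dd^cu$ is continuous on some nonempty open set. The entries of the complex Hessian include, up to constant factors, all the derivatives $u_{x_jx_l}$ and $u_{x_jz}$. So the map
$$\pi(z,x)=\nabla_xu(z,x)$$
is $C^1$ on a nonempty open subset $O$ of $\{z\in\tilde Y,\ x\in B_z\}$. By convexity, $x$ is a minimizer in the definition of $\psi(z,\pi(z,x))$. After shrinking $O$, we may assume that $\pi$ has constant rank and that $\eta\ne3$ on $O$.

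Suppose first that $z\in C_{\pi(z,x)}$ for all $(z,x)\in O$. Then there is always a second minimizer, on $\partial B_z$. By Proposition \ref{prop:diff}, $z$ is an isolated point of $C_{\pi(z,x)}$. On a level set of $\pi$, therefore, $z$ takes only countably many values. These level sets are manifolds of dimension at least two, so locally they are open subsets of the planes $\{z=\text{const}\}$. Hence $\pi$ has rank two and $u_{x_jx_l}=0$ on $O$. Since $dd^cu\ge0$, this forces $u_{x_jz}=0$ as well. Then $\pi$ has rank zero, a contradiction.

So there is a point $(z_0,x_0)\in O$ with $z_0\in\Omega_{\pi(z_0,x_0)}$. By continuity, $z_0\in\Omega_{\pi(z_0,x)}$ for all $x$ near $x_0$. By Proposition \ref{prop:diff} the corresponding minimizers are unique, so $\pi(z_0,\cdot)$ is injective near $x_0$. By invariance of domain and Sard's theorem, it has an invertible derivative at some such $x$. Its local inverse is $-\nabla_p\psi(z_0,\cdot)$. Thus $\psi(z_0,\cdot)$ is $C^2$ on a nonempty open set of $p$ for which $z_0\in\Omega_p$. This contradicts Propositions \ref{prop:dense} and \ref{prop:log}.
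\end{proof}

\section{Proof of Proposition \ref{prop:embed}}\label{sec:embed}

We need two known results. Let $L$ be a compact three-manifold, possibly with boundary. A \emph{formal totally real embedding} of $L$ is an embedding $\iota\colon L\to\C^3$, together with a homotopy of injective bundle maps from $d\iota$ to one with totally real image.

\begin{theorem}[Gromov {\cite[\S2.4.5]{Gromov}}; see also {\cite[Ch.\ 7]{CE}}]\label{thm:gromov}
Any formal totally real embedding can be deformed, through formal totally real embeddings and by a $C^0$-small isotopy, to a totally real embedding with the constant homotopy. If the homotopy is already constant near a closed subset, the deformation can be taken to be fixed near that subset.
\end{theorem}

\begin{theorem}[see {\cite[Thm.\ 20]{FFW}}]\label{thm:mergelyan}
Let $S_0\subset S$ be compact subsets of a complex manifold, each with a basis of Stein neighbourhoods. Suppose $\overline{S\setminus S_0}$ is a smooth totally real submanifold, possibly with boundary. Then every smooth function near $S$ that is holomorphic near $S_0$ is a limit in $C^1(S)$ of functions holomorphic near $S$.
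\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:embed}]
\emph{Step 1: a smooth embedding.} The complex tangent bundle of $M$ is pulled back from $\C\setminus\{0,1\}$, so it is topologically trivial. By Hirsch's theorem for open manifolds \cite{Hirsch}, there is an immersion $M\to\C^3$ whose differential is homotopic, through real isomorphisms, to a complex linear one.

The set $T_G$ is a cell complex with exactly two $3$-cells. They are the top cells of the closed oriented three-manifolds $N_1,N_2$ lying over the two loops of $G$. A regular neighbourhood $W$ of $T_G$ is obtained from a regular neighbourhood $W_2$ of the $2$-skeleton by attaching two $3$-handles. By general position, we may assume that the immersion embeds $W_2$, and that the images $A_1,A_2$ of the two cores meet the image of $W_2$ only along their boundaries. We may also assume that $A_1\cup A_2$ has only finitely many multiple points, all of them transverse double points.

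The images of $N_1$ and $N_2$ have intersection number zero in $\C^3$. Inside $M$ we can push $N_1$ off $N_2$, using a small nowhere vanishing section $x$ over the first loop. Therefore the points of $A_1\cap A_2$ cancel algebraically. By adding a local double point if necessary, we make the number of self-intersections of each $A_j$ even.

The complement of the image of $W_2$ is simply connected. So the Whitney trick \cite{Whitney} makes $A_1$ and $A_2$ embedded and disjoint, without moving their boundaries. The normal framings along the boundaries extend, because $\pi_2(SO(3))=0$. We thus obtain an embedding $\iota\colon W\to\C^3$. Its differential is homotopic to a complex linear isomorphism over $W_2$. The same is then true over $W$, since $SO(6)/U(3)\cong\mathbb{CP}^3$ has trivial third homotopy group. Fix such a homotopy.

\emph{Step 2: the vertex.} Let $I$ be a short line segment centred at the vertex of $G$. Then $T_I$ is a real analytic totally real three-manifold in $M$. By Theorem \ref{thm:gromov}, real analytic approximation and isotopy extension, we may assume that $\iota$ is totally real and real analytic on $T_I$. By homotopy lifting, we may also assume that our homotopy is constant on the tangent bundle of $T_I$.

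The restriction $\iota|_{T_I}$ extends to a biholomorphic map near $T_I$. Along $T_I$, our homotopy is now a homotopy of normal framings, from that of $\iota$ to that of this holomorphic extension. We realize it by an isotopy, using the uniqueness of tubular neighbourhoods. After this, $\iota$ is holomorphic and the homotopy is constant near $T_D$, where $D$ is a small closed disc around the vertex.

\emph{Step 3: the edges.} Away from the vertex, $T_G$ is a totally real three-manifold. Apply the relative form of Theorem \ref{thm:gromov} to it, keeping it fixed over a neighbourhood of $D$. Since the isotopy is $C^0$-small, we obtain an injective map $\iota\colon T_{D\cup G}\to\C^3$. It is biholomorphic near $T_D$ and is a totally real embedding over the rest of $G$.

The function $s$ of \eqref{eq:s} is psh, and it becomes strictly psh on adding a strictly subharmonic function from the base. So the set $\{s<\delta\}$ over any open subset of $V$ is Stein. Hence $T_D$ and $T_{D\cup G}$ have bases of Stein neighbourhoods. By Theorem \ref{thm:mergelyan}, we can approximate $\iota$ in $C^1$ on $T_{D\cup G}$ by a map $\Psi$ that is holomorphic near this set.

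For a close enough approximation, $\Psi$ is injective on $T_G$. At each point of $T_G$, its differential sends a totally real three-plane onto a totally real three-plane, so it is invertible. Therefore $\Psi$ is biholomorphic on a neighbourhood of $T_G$.
\end{proof}

\end{document}
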